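\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hatm}{\widehat{m}}
\newcommand{\hy}{\hat{y}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introMain}{Theorem~\ref{main}}
\newtheorem*{introCubic}{Theorem~\ref{cubic}}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Non-elliptic webs are dual to theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

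\begin{abstract}
The coordinate ring of a Grassmannian carries two structures of quite different origin. One is the \emph{theta basis} of Gross, Hacking, Keel and Kontsevich, which is defined by counting broken lines and contains every cluster monomial. The other comes from the dimer model, which makes each $SL_r$ \emph{web} into a linear functional on the part of degree $r$.

We define \emph{non-elliptic} webs in every rank and prove that each of them belongs to the basis dual to the theta basis. For $r=3$, it follows that Kuperberg's web basis is exactly dual to the cubic theta functions of any Grassmannian. In particular, every cubic cluster variable is one of Lam's web immanants. The link between the two structures is the twist of Muller and Speyer, under which a web is non-elliptic precisely when its weight is a cluster monomial.
\end{abstract}

\maketitle

\section{Introduction and survey of results}

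Section~\ref{sec informal} describes the problem and its solution in words, and Section~\ref{sec earlier} places them in the literature. Sections~\ref{sec notation} to~\ref{sec theta intro} contain just enough definitions for the precise statements, which are in Section~\ref{sec main intro}. A plan of the proofs follows in Section~\ref{sec outline}.

\subsection{Informal summary}\label{sec informal}

The homogeneous coordinate ring $R$ of $Gr(k,n)$ is a cluster algebra~\cite{Sco}. Its cluster variables of degree one are the Pl\"ucker coordinates, and these count matchings of planar bipartite graphs. An element of degree $r$ similarly counts $r$-fold matchings, with certain coefficients. An $r$-fold matching may be read as a \emph{web}, a diagram for an $SL_r$-invariant tensor, and the coefficient depends linearly on this tensor. Thus webs are linear functionals on the degree $r$ part $R_r$ of $R$.

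For $r=3$, Kuperberg~\cite{Kup} found a basis of invariant tensors: the \emph{non-elliptic} webs, whose internal faces all have at least six sides. The dual basis of $R_3$ consists of Lam's \emph{web immanants}~\cite{Lam15}. In the cases that have been computed, a cubic cluster variable has always turned out to be a single web immanant. This raises two questions.
\begin{quote}
Is every cubic cluster variable of every Grassmannian a web immanant? Are the web immanants the cubic part of a canonical basis of $R$?
\end{quote}
The difficulty is that the cubic cluster variables have not been classified, and the cluster algebras involved are almost all of wild type.

We answer both questions affirmatively: the web immanants are the cubic theta functions. The reason is not special to rank three. The twist of Muller and Speyer~\cite{MS} rewrites the weight of a web as a Laurent monomial in a cluster, with one variable for each face. For a trivalent web, the exponent at an internal face with $2b$ sides is $b-3$. Kuperberg's condition therefore says that this Laurent monomial is a \emph{cluster monomial}, and a cluster monomial occurs in the Laurent expansion of only one theta function.

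Requiring these exponents to be nonnegative gives a definition of non-elliptic webs for any $r$. We show that each such web is dual to a theta function, and that no other web on a reduced graph has this property. We also find all linear relations among non-elliptic webs. For $r\geq 4$ they need not span (Appendix~\ref{app benzene}), so only for $r\leq 3$ do we describe every theta function of degree $r$.

\subsection{Earlier work}\label{sec earlier}

Web immanants were defined for matrices by Pylyavskyy~\cite{Pyl} and for Grassmannians by Lam~\cite{Lam15}. Fraser, Lam and Le~\cite{FLL} constructed the pairing between webs and $R_r$ for all $r$. In degree two, Lam~\cite{Lam19} identified the immanants with Lusztig's dual canonical basis, and noted that the canonical basis is not understood combinatorially in degree three; see also Fraser~\cite{Fra23}. Kuperberg's basis is known to differ from the dual canonical basis~\cite{KK} and from the Satake basis~\cite{FKK}.

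The closest precedents for our results concern $k=3$ and $k=4$. Fraser, Lam and Le computed the pairing for $Gr(3,9)$. Elkin, Musiker and Wright~\cite{EMW} found the webs dual to the known cubic cluster variables of $Gr(3,n)$, and Zhang, Tang and Zhao~\cite{ZTZ} treated $Gr(4,8)$. Banaian, Catania, Gaetz, Moore, Musiker and Wright~\cite{BCGMMW} treated $Gr(3,12)$ and $Gr(4,12)$. They also combined the twist with $r$-fold matchings, and our equation~\eqref{coefficient} is a form of their Theorem~3.4. The identifications in these papers rest on explicit lists of webs. Our argument is uniform in $k$ and $n$, and it also covers the immanants which are not cluster monomials.

Kuperberg asked for an extension of his theory to higher rank. Gaetz, Pechenik, Pfannerer, Striker and Swanson~\cite{GPPSS} gave one for $SL_4$, and a reducedness condition in arbitrary rank, phrased in terms of strands, is discussed in~\cite{Pec}. Our condition is instead one linear inequality for each face. It may be read as nonpositive curvature, as Kuperberg's condition is in~\cite{Kup,FKK}.

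\subsection{Notation}\label{sec notation}

Fix $0<k<n$ and put $[n]=\{1,\ldots,n\}$. The ring $R$ is generated by the Pl\"ucker coordinates $\Delta_I$, for $k$-element subsets $I\subset[n]$. We give $\Delta_I$ degree $1$ and weight equal to the indicator vector of $I$. Thus $R_r$ is the sum of the weight spaces $R_\lambda$ with $0\leq\lambda_i\leq r$ and $\sum\lambda_i=kr$. For such a $\lambda$, let
\[ \Inv_\lambda:=\mathrm{Hom}_{SL_r}\Big(\textstyle\bigwedge^{\lambda_1}\CC^r\otimes\cdots\otimes\bigwedge^{\lambda_n}\CC^r,\ \CC\Big). \]

\subsection{Webs as functionals}

By a \newword{graph} we mean a finite graph $G$ embedded in a disc, with $n$ boundary vertices numbered clockwise and with its internal vertices properly colored black and white. Each boundary vertex lies on a single edge, its \newword{leg}, which leads to an internal vertex. If that vertex is a leaf, we call the component a \newword{lollipop}. We write $E$ and $F$ for the sets of edges and faces. The set $F^\circ$ of \newword{internal faces} consists of those which do not meet the boundary circle.

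An \newword{$r$-fold matching} is a vector $m\in\ZZ_{\geq0}^E$ of \emph{multiplicities} whose sum at each internal vertex is $r$. Its \newword{type} is the vector $\lambda$ given by
\[ \lambda_i=\begin{cases} m_e&\text{if the $i$th leg $e$ ends at a white vertex,}\\ r-m_e&\text{if it ends at a black vertex.}\end{cases} \]
A \newword{matching} $M$ is a $1$-fold matching, and its type is the indicator vector of a set $\partial M\subset[n]$. We consider only graphs which have matchings, with $|\partial M|=k$. A \newword{web} of rank $r$ is a pair $W=(G,m)$ where $m$ is an $r$-fold matching with no zero entries.

For edge weights $z\in\CC^E$, the \newword{boundary measurement} $\DD_G(z)$ is the point of the affine cone over $Gr(k,n)$ with
\[ \Delta_I(\DD_G(z))=\sum_{\partial M=I}z^M \]
(see \cite[Theorem~3.3]{MS}). For $P\in R$, define
\[ \langle m,P\rangle:=\text{the coefficient of $z^m$ in the polynomial }P(\DD_G(z)). \]
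We also write this as $\langle W,P\rangle$ when $W=(G,m)$ is a web. The functional $\langle W,-\rangle$ carries the same information as the tensor invariant $[W]\in\Inv_\lambda$ depicted by $W$ (Theorem~\ref{FLL}).

\subsection{Non-elliptic webs}

Let $m$ be an $r$-fold matching, and let $f$ be an internal face bounded by a closed walk $e_1,\ldots,e_{2b}$. The \newword{excess} of $f$ is
\begin{equation}\label{excess}
\kappa_f(m):=r(b-1)-\sum_{i=1}^{2b}m_{e_i}.
\end{equation}
A web is \newword{non-elliptic} if each of its components reaches the boundary and each internal face has nonnegative excess. When $r=3$ and all multiplicities are $1$, the excess is $b-3$, and we recover Kuperberg's definition.

The following operations on webs, and their inverses, will be called \newword{flat moves}.
\begin{enumerate}
\item[(i)] Delete a vertex of degree two with two internal neighbors, and merge those neighbors.
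\item[(ii)] Delete a vertex of degree two between a leg and an internal edge. The latter edge becomes the new leg and keeps its multiplicity.
\item[(iii)] At a square face of excess zero, make the replacement in Figure~\ref{fig square}.
\end{enumerate}
On the underlying graphs, these are Postnikov's moves in the form given in \cite[Section~3.4]{MS}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.85,every node/.style={font=\small}]
\begin{scope}
\draw (-1.5,1.5)--node[above]{$m_1$}(1.5,1.5)--node[right]{$m_2$}(1.5,-1.5)--node[below]{$m_3$}(-1.5,-1.5)--node[left]{$m_4$}(-1.5,1.5);
\foreach \x in {-1,1} \foreach \y in {-1,1} \draw (1.5*\x,1.5*\y)--(2*\x,2*\y);
\fill (-1.5,1.5) circle (.11) (1.5,-1.5) circle (.11);
\draw[fill=white] (1.5,1.5) circle (.11) (-1.5,-1.5) circle (.11);
\end{scope}
\draw[<->] (2.9,0)--(4.1,0);
\begin{scope}[xshift=7.5cm]
\draw (-.7,.7)--node[above]{$m_3$}(.7,.7)--node[right]{$m_4$}(.7,-.7)--node[below]{$m_1$}(-.7,-.7)--node[left]{$m_2$}(-.7,.7);
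\foreach \x in {-1,1} \foreach \y in {-1,1} \draw (.7*\x,.7*\y)--(2*\x,2*\y);
\node[left] at (-1.05,.95) {$m_4+m_1$};
\node[right] at (1.05,.95) {$m_1+m_2$};
\node[right] at (1.05,-.95) {$m_2+m_3$};
\node[left] at (-1.05,-.95) {$m_3+m_4$};
\fill (-1.5,1.5) circle (.11) (1.5,-1.5) circle (.11) (.7,.7) circle (.11) (-.7,-.7) circle (.11);
\draw[fill=white] (1.5,1.5) circle (.11) (-1.5,-1.5) circle (.11) (-.7,.7) circle (.11) (.7,-.7) circle (.11);
\end{scope}
\end{tikzpicture}
\caption{The flat square move, defined when $m_1+m_2+m_3+m_4=r$.}
\label{fig square}
\end{figure}

\subsection{The theta basis}\label{sec theta intro}

Gross, Hacking, Keel and Kontsevich~\cite{GHKK} associate \emph{theta functions} to a cluster algebra. Those which lie in $R$ form a basis $\Theta$ of $R$ containing all cluster monomials, and $\Theta_\lambda:=\Theta\cap R_\lambda$ is a basis of $R_\lambda$. Section~\ref{sec theta} recalls the few features of the construction that we use.

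\subsection{The main theorem}\label{sec main intro}

The two statements below carry the numbers under which they reappear in Section~\ref{sec main}.

\begin{introMain}
Let $W$ and $W'$ be webs of rank $r$ and type $\lambda$.
\begin{enumerate}
\item If $W$ is non-elliptic, there is a theta function $\theta_W\in\Theta_\lambda$ such that $\langle W,\theta_W\rangle=1$ and $\langle W,\theta\rangle=0$ for every other $\theta\in\Theta_\lambda$.
\item If $W$ and $W'$ are non-elliptic, then $\theta_W=\theta_{W'}$ if and only if they are related by flat moves.
\item If the graph of $W$ is reduced and some internal face has negative excess, then the numbers $\langle W,\theta\rangle$, for $\theta\in\Theta_\lambda$, are nonnegative integers with sum at least $2$.
\end{enumerate}
\end{introMain}

\begin{introCubic}
For all $k$ and $n$, the theta functions in $R_3$ are exactly the web immanants. In particular, every cluster monomial of degree three is a web immanant.
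\end{introCubic}

\begin{example}\label{ex hexagon}
Let $G$ be a hexagon $v_1\cdots v_6$ in which $v_i$ is joined to boundary vertex $i$, and is white when $i$ is odd. With all multiplicities equal to $1$, this is a non-elliptic web $W$ of rank $3$ and type $\lambda=(1,2,1,2,1,2)$, and $k=3$. Let $\ell$ be the product of the weights of the legs, $\alpha$ the product over the edges $v_1v_2$, $v_3v_4$, $v_5v_6$, and $\beta$ the product over the remaining three edges. The space $R_\lambda$ has dimension six, and $\Theta_\lambda$ consists of the following cluster monomials.
\[ \begin{array}{c|c}
\theta&\theta\circ\DD_G\\ \hline
\Delta_{234}\Delta_{456}\Delta_{126}&\ell\alpha\beta\\
\Delta_{245}\Delta_{146}\Delta_{236}&\ell\alpha^2\\
\Delta_{124}\Delta_{346}\Delta_{256}&\ell\beta^2\\
\Delta_{123}\Delta_{246}\Delta_{456},\ \ \Delta_{345}\Delta_{246}\Delta_{126},\ \ \Delta_{156}\Delta_{246}\Delta_{234}&0
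\end{array} \]
The weight $\ell\alpha\beta$ of $W$ appears just once, and $\theta_W=\Delta_{234}\Delta_{456}\Delta_{126}$.
\end{example}

\subsection{Outline of paper}\label{sec outline}

Section~\ref{sec twist} collects what we need about matchings and the twist. Section~\ref{sec strands} shows that the graph of a non-elliptic web is reduced, so that the twist applies to it. Section~\ref{sec theta} treats theta functions. In Section~\ref{sec main} we return to the main theorem and draw its consequences. Section~\ref{sec bridges} uses bridges to pass from an arbitrary reduced graph to one which gives a cluster of $R$, and Section~\ref{sec proof} assembles the proof. Appendix~\ref{app} works out two examples in higher rank.

\section{Matchings and the twist}\label{sec twist}

\subsection{Matchings and tensor invariants}

\begin{lemma}\label{konig}
Every $r$-fold matching $m$ is a sum of $r$ matchings. Consequently, $\langle m,-\rangle$ is not zero.
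\end{lemma}

\begin{proof}
Replace each edge $e$ by $m_e$ parallel edges. This gives a bipartite multigraph in which internal vertices have degree $r$ and boundary vertices have degree at most $r$. By K\"onig's theorem it has a proper edge coloring with $r$ colors, and each color class is a matching $M_j$. The coefficient of $z^m$ in $\prod_j\Delta_{\partial M_j}(\DD_G(z))$ is then positive.
\end{proof}

An $r$-fold matching $m$ of type $\lambda$ defines a tensor $[m]\in\Inv_\lambda$. One places $\bigwedge^{m_e}\CC^r$ on the edge $e$, contracts with the volume form or its dual at each internal vertex, and fixes the sign as in~\cite{FLL}.\footnote{In~\cite{FLL}, all legs end at white vertices. This is arranged by inserting white vertices of degree two, which changes neither the type nor $\langle m,-\rangle$.}

\begin{thm}[{\cite[Section~4]{FLL}}]\label{FLL}
There is a perfect pairing $\Inv_\lambda\times R_\lambda\to\CC$ which takes the value $\langle m,P\rangle$ on $([m],P)$, for every $r$-fold matching $m$ of type $\lambda$ on every graph.
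\end{thm}

\subsection{Twisted face coordinates}

The \newword{positroid} of $G$ is the set of boundaries of its matchings. It is \newword{uniform} if it contains every $k$-element subset of $[n]$. Following~\cite{MS}, we call $G$ \newword{reduced} if all its components reach the boundary, its only internal leaves belong to lollipops, and no graph with the same positroid has fewer faces. Each face $f$ of a reduced graph has a \emph{source label} $I(f)$, a $k$-element subset of $[n]$ \cite[Section~4.2]{MS}.

For $f\in F^\circ$, walk clockwise around $f$. Let $\delta_f\in\ZZ^E$ be $1$ on the edges traversed from white to black, $-1$ on those traversed from black to white, and $0$ elsewhere. If an edge $e$ separates two internal faces $f$ and $f'$, then $(\delta_f)_e=-(\delta_{f'})_e$.

\begin{thm}[{\cite[Theorem~7.1, Propositions~5.5 and~7.6, Corollaries~5.7 and~5.11]{MS}}]\label{twist}
Let $G$ be reduced, let $\Pi$ be the cone over the open positroid variety of its positroid, and let $\tau$ be the right twist, an automorphism of $\Pi$.
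\begin{enumerate}
\item The map $\DD_G$ sends $(\CC^\times)^E$ onto a dense subset of $\Pi$.
\item The functions $x_f:=\Delta_{I(f)}\circ\tau\circ\DD_G$, for $f\in F$, are multiplicatively independent Laurent monomials in $z$.
\item For each matching $M$, there are integers $\kappa_f(M)$ with $z^M=\prod_{f\in F}x_f^{\kappa_f(M)}$. For $f\in F^\circ$ they are given by~\eqref{excess} with $r=1$.
\item For $f\in F^\circ$, we have $z^{\delta_f}=\prod_e x_{f(e)}^{-(\delta_f)_e}$, where $e$ runs over the edges of $f$ and $f(e)$ is the face across $e$.
\end{enumerate}
\end{thm}

Multiplying (3) over the matchings in Lemma~\ref{konig}, we obtain for each $r$-fold matching $m$ a vector $\kappa(m)\in\ZZ^F$ with $z^m=x^{\kappa(m)}$. Its entries at internal faces are the excesses. Since $P\circ\DD_G=(P\circ\tau^{-1})\circ\tau\circ\DD_G$, we conclude that
\begin{equation}\label{coefficient}
\langle m,P\rangle=\text{the coefficient of }\prod_{f\in F}\Delta_{I(f)}^{\kappa_f(m)}\text{ in the Laurent expansion of }P\circ\tau^{-1}.
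\end{equation}

\section{Strands of non-elliptic webs}\label{sec strands}

To draw the \newword{strands} of a graph, put a crossing at the midpoint of every edge, legs included. Join the crossings on consecutive edges at each internal vertex by arcs, running clockwise around white vertices and counterclockwise around black ones. The two loose ends at each leg are continued to the boundary circle. Every crossing has two \emph{vertex quadrants}, each bounded by one incoming and one outgoing arc, and two \emph{face quadrants}, each bounded by two incoming or two outgoing arcs.

We use Postnikov's criterion \cite[Theorem~13.2]{Pos}; see also \cite[Theorem~4.1]{MS}. Suppose that all components of $G$ reach the boundary and that its only internal leaves belong to lollipops. Then $G$ is reduced provided that, lollipops aside, no strand is closed, no strand crosses itself, and no two strands pass through two common crossings in the same order.

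\begin{prop}\label{reduced}
The graph of a non-elliptic web is reduced.
\end{prop}

For $r=3$ this is known~\cite{Lam15,HR}. The proof below is the usual Gauss--Bonnet argument for rhombic embeddings and consistent dimer models~\cite{KS,Boc}, with an inequality in place of an equality at each face.

\begin{proof}
An edge of multiplicity $r$ is an entire component, and so it is a lollipop. In particular, there are no other internal leaves. We ignore the lollipops, so that $a_e:=2\pi m_e/r$ lies in $(0,2\pi)$ for every edge.

At the crossing on $e$, assign the angle $a_e$ to each face quadrant and the angle $\pi-a_e$ to each vertex quadrant. The latter may be negative, which does no harm. Two adjacent quadrants have total angle $\pi$. The strands cut the disc into regions, and those not meeting the boundary circle are open discs, one for each internal vertex and each internal face. Define the curvature of such a region to be $2\pi-\sum(\pi-\text{angle})$, summed over its corners. The curvature is $2\pi-\sum a_e=0$ at a vertex, and it is $-2\pi\kappa_f(m)/r\leq0$ at a face $f$.

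Let $C$ be a simple closed curve made of arcs of strands. At each crossing on $C$, define the \emph{turning} to be $\pi$ minus the total angle inside $C$. By Euler's formula, the turnings and the curvatures of the enclosed regions add up to $2\pi$. Hence
\begin{equation}\label{GB}
\text{the total turning of $C$ is at least }2\pi.
\end{equation}
The turning is zero where $C$ follows a strand straight through a crossing. It is $\pm a_e$ if the two arcs of $C$ bound a vertex quadrant, and $\pm(\pi-a_e)$ if they bound a face quadrant.

If a strand crosses itself, a shortest loop in it is a simple closed curve with one corner. The arcs there bound a vertex quadrant, so the total turning is $\pm a_e<2\pi$. A closed strand without self-crossings has total turning $0$. Both contradict~\eqref{GB}.

Finally, suppose that two strands cross at $e$ and that their parts after $e$ meet again. Follow the first strand from $e$ to the first crossing $e'$ which lies after $e$ on the second. The two segments from $e$ to $e'$ form a simple closed curve. It has two corners, and at each of them the arcs bound a face quadrant. Each turning is less than $\pi$, again contradicting~\eqref{GB}.
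\end{proof}

\begin{lemma}\label{moves excess}
Flat moves on a non-elliptic web preserve the type and the excess of every internal face. In particular, the result is non-elliptic.
\end{lemma}

\begin{proof}
The claim about types is immediate. Rewrite~\eqref{excess} as $2\kappa_f(m)+2r=\sum_i(r-2m_{e_i})$. The two edges at a vertex of degree two contribute opposite amounts to this sum, which handles~(i). Move~(ii) does not affect internal faces. In move~(iii), the square still has excess zero. The face above it loses the term $r-2m_1$ and gains
\[ (r-2m_4-2m_1)+(r-2m_3)+(r-2m_1-2m_2)=r-2m_1, \]
and likewise on the other three sides.
\end{proof}

\section{Theta functions}\label{sec theta}

\subsection{Seeds and broken lines}

Let $A$ be obtained from $R$ by inverting the $n$ cyclically consecutive Pl\"ucker coordinates, which are the frozen variables. A seed of $A$ consists of a cluster $(x_j)_{j\in F}$, a set $F^\circ\subset F$ of mutable indices, and an $F\times F^\circ$ exchange matrix $B$ whose $F^\circ\times F^\circ$ part is skew-symmetric. As usual, $\hy_j:=\prod_i x_i^{B_{ij}}$. We regard $\ZZ^{F^\circ}$ as a subset of $\RR^F$, with the standard dot product.

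By~\cite{Sco}, a reduced graph with uniform positroid gives a seed. Its cluster is $(\Delta_{I(f)})_{f\in F}$, its mutable indices are the internal faces, and its quiver is dual to the graph. We identify this cluster with the monomials $x_f$ of Theorem~\ref{twist}. Part~(4) of that theorem then reads
\begin{equation}\label{yhat}
\hy_f=z^{\delta_f}.
\end{equation}
In particular, $B$ has full rank. (With the opposite convention for orienting the quiver, negate all the $\delta_f$. Nothing below depends on this choice.)

Fix a seed and a generic point $Q\in\RR_{>0}^F$. The \newword{theta function} $\vartheta_g$ is $1$ for $g=0$. For other $g\in\ZZ^F$ it is a sum over \emph{broken lines} \cite[Section~3]{GHKK},
\begin{equation}\label{broken}
\vartheta_g=\sum_\gamma c(\gamma)\,x^g\,\hy^{\,\nu(\gamma)}.
\end{equation}
We need only the following description of its terms.
\begin{itemize}
\item A broken line is a piecewise linear path $\gamma:(-\infty,0]\to\RR^F$ with finitely many pieces and with $\gamma(0)=Q$.
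\item Each piece carries a vector $\nu\in\ZZ_{\geq0}^{F^\circ}$ and has velocity $-(g+B\nu)$. The first piece carries $0$ and the last carries $\nu(\gamma)$.
\item When $\gamma$ bends at a point $p$, the vector $\nu$ increases by a nonzero $\nu'\in\ZZ_{\geq0}^{F^\circ}$ with $\nu'\cdot p=0$.
\item The coefficients $c(\gamma)$ are positive integers, and the unique unbent line has coefficient $1$.
\end{itemize}
The walls at which bends occur are invariant under translation in the frozen directions. The walls, and the functions of $\hy$ attached to them, are determined by the mutable part of $B$. Thus $x^{-g}\vartheta_g$, as a function of $\hy$, depends only on the mutable parts of $B$ and $g$.

\begin{thm}[\cite{GHKK}; see \cite{SW} for the Grassmannian]\label{basis}
The sums~\eqref{broken} are finite, and the $\vartheta_g$, for $g\in\ZZ^F$, form a basis of $A$. This basis is independent of the seed and of $Q$, consists of weight vectors, and contains the cluster monomials. The set $\Theta$ of its members lying in $R$ is a basis of $R$.
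\end{thm}

\subsection{The twist permutes the theta functions}

The twist of the uniform positroid variety acts on $A$. The next result says that it is a quasi-cluster automorphism in the sense of Fraser~\cite{Fra16}. It builds on work of Marsh and Scott~\cite{MaSc}.

\begin{thm}[\cite{CLSW,Pre}]\label{quasi}
Let $\eta:A\to A$ be the pullback along $\tau$ or $\tau^{-1}$. Then $\eta$ inverts each frozen variable. For every seed $(x,B)$ there is a seed $(x',B')$, with the same mutable part of the exchange matrix, such that $\eta(x_j)/x'_j$ is a Laurent monomial in the frozen variables and $\eta(\hy_j)=\hy'_j$, for all mutable $j$.
\end{thm}

\begin{cor}\label{permutes}
The map $\eta$ permutes the theta functions of $A$.
\end{cor}

\begin{proof}
We have $\eta(x^g)=(x')^{g'}$, where $g\mapsto g'$ is a bijection of $\ZZ^F$ which preserves mutable coordinates. By the remark before Theorem~\ref{basis}, $\eta$ carries the theta function of $(x,B)$ indexed by $g$ to that of $(x',B')$ indexed by $g'$.
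\end{proof}

\subsection{Negative exponents}

A cluster monomial of a seed occurs in the expansion of only one theta function, and it is the whole of that theta function; compare \cite[Proposition~3.8 and Section~6]{GHKK} and~\cite{Man}. We need a version of these facts which keeps track of supports.

\begin{lemma}\label{negative}
Let $\gamma$ be a broken line in~\eqref{broken} with $\nu:=\nu(\gamma)\neq0$, and let $h:=g+B\nu$.
\begin{enumerate}
\item There is an index $j$ with $\nu_j>0$ and $h_j<0$.
\item There is an index $j$ with $\nu_j>0$ and $g_j<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last bend occurs at a point $Q+sh$ with $s>0$. Its increment $\nu'$ satisfies $0\leq\nu'\leq\nu$ and $\nu'\cdot(Q+sh)=0$. As $\nu'\cdot Q>0$, we get $\nu'\cdot h<0$, which gives~(1).

For~(2), let $\nu(t)$ be the vector carried at time $t$, and put $\phi(t):=\nu(t)\cdot\gamma(t)$. The condition at the bends makes $\phi$ continuous. It vanishes on the first piece, and $\phi(0)=\nu\cdot Q>0$. So $\phi$ has positive derivative on some piece. By skew-symmetry, that derivative is
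\[ -\nu(t)\cdot(g+B\nu(t))=-\nu(t)\cdot g. \]
Since $0\leq\nu(t)\leq\nu$, the claim follows.
\end{proof}

\section{The main theorem}\label{sec main}

Here is the main theorem again. Its proof occupies Sections~\ref{sec bridges} and~\ref{sec proof}; the present section records what follows from it.

\begin{thm}\label{main}
Let $W$ and $W'$ be webs of rank $r$ and type $\lambda$.
\begin{enumerate}
\item If $W$ is non-elliptic, there is a theta function $\theta_W\in\Theta_\lambda$ such that $\langle W,\theta_W\rangle=1$ and $\langle W,\theta\rangle=0$ for every other $\theta\in\Theta_\lambda$.
\item If $W$ and $W'$ are non-elliptic, then $\theta_W=\theta_{W'}$ if and only if they are related by flat moves.
\item If the graph of $W$ is reduced and some internal face has negative excess, then the numbers $\langle W,\theta\rangle$, for $\theta\in\Theta_\lambda$, are nonnegative integers with sum at least $2$.
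\end{enumerate}
\end{thm}

\subsection{Linear independence in every rank}

Let $\Theta_\lambda^*$ be the basis of $\Inv_\lambda$ dual to $\Theta_\lambda$ under the pairing of Theorem~\ref{FLL}. The theorem may be restated in terms of tensors.

\begin{cor}\label{independent}
A web on a reduced graph has its invariant in $\Theta_\lambda^*$ if and only if it is non-elliptic. Non-elliptic webs related by flat moves have the same invariant, and the invariants of the different classes are linearly independent.
\end{cor}

\begin{remark}
The coefficient of $\theta_W$ in the theta expansion of any $P\in R_\lambda$ is $\langle W,P\rangle$. For $P=\Delta_{I_1}\cdots\Delta_{I_r}$ and $W=(G,m)$, this is the number of ways to write $m=M_1+\cdots+M_r$ with $\partial M_j=I_j$.
\end{remark}

\subsection{Degree three}

Let $r=3$. Kuperberg~\cite{Kup} proved that $\Inv_\lambda$ has a basis given by the trivalent bipartite diagrams of type $\lambda$ with no closed components and no internal face of fewer than six sides. We regard these as webs by giving each edge multiplicity $1$, with two adjustments. An arc between two boundary vertices receives a vertex of degree two, with multiplicities $1$ and $2$. A boundary vertex with $\lambda_i=0$ or $3$ receives a black or white lollipop, respectively.

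The \newword{web immanants} of weight $\lambda$ are the members of the basis of $R_\lambda$ dual to Kuperberg's basis. By~\cite{FLL}, this agrees with the definition in~\cite{Lam15}.

\begin{thm}\label{cubic}
For all $k$ and $n$, the theta functions in $R_3$ are exactly the web immanants. In particular, every cluster monomial of degree three is a web immanant.
\end{thm}

\begin{proof}
Kuperberg's webs are non-elliptic in our sense. By Theorem~\ref{main}(1), his basis is contained in the basis $\Theta_\lambda^*$. The two bases are therefore equal, and so are their duals.
\end{proof}

The same proof, applied to noncrossing arcs, shows that the quadratic theta functions are Lam's Temperley--Lieb immanants.

\subsection{Laurent formulas for twisted cubic cluster variables}

For a $3$-fold matching $m$ and a web $W$ in Kuperberg's basis, let $[m:W]$ be the coefficient of $[W]$ in $[m]$. It is computed by Kuperberg's rules for removing loops, bigons and squares. The next corollary extends the formulas of~\cite{EMW} for cubic cluster variables to all Grassmannians.

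\begin{cor}
Let $X\in R_\lambda$ be a cluster monomial of degree three. There is a web $W$ in Kuperberg's basis such that, for every reduced graph $G$ with uniform positroid,
\[ X\circ\tau^{-1}=\sum_m\,[m:W]\prod_{f\in F}\Delta_{I(f)}^{\kappa_f(m)}, \]
where $m$ runs over the $3$-fold matchings of $G$ of type $\lambda$.
\end{cor}

\begin{proof}
By Theorem~\ref{cubic}, $X=\theta_W$ for some $W$. Then $\langle m,X\rangle=[m:W]$, and we apply~\eqref{coefficient}.
\end{proof}

\subsection{Universal positivity}

Fock and Goncharov~\cite{FG} conjectured that a canonical basis should generate the cone of elements whose Laurent coefficients are nonnegative in every cluster. This fails for some cluster algebras~\cite{LLZ}. It holds for the cubic part of any Grassmannian.

\begin{cor}
An element $P\in R_3$ has nonnegative Laurent coefficients in every cluster if and only if it is a nonnegative combination of web immanants.
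\end{cor}

\begin{proof}
Theta functions have nonnegative coefficients by~\eqref{broken}. Conversely, if $P$ has nonnegative coefficients in every cluster, then so does $P\circ\tau^{-1}$, by Theorem~\ref{quasi}. The coefficient of $\theta_W$ in $P$ is $\langle W,P\rangle$. By Lemma~\ref{completion} below and~\eqref{coefficient}, it is a Laurent coefficient of $P\circ\tau^{-1}$ in some cluster.
\end{proof}

\section{Completing a graph by bridges}\label{sec bridges}

The graph of a web rarely has uniform positroid, so it rarely gives a seed of $A$. We will enlarge it using edges of multiplicity zero. This creates internal faces whose excess may be negative, and the point of this section is to make those faces irrelevant.

A \newword{bridge} at $i$ is a new edge from the $i$th leg to the $(i+1)$st, drawn in the boundary face between them. There are two kinds, according to whether its white end is at $i$ or at $i+1$. If the internal end of a leg has the required color, the bridge is attached there. Otherwise it is attached to a new vertex subdividing the leg.

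The positroid of a reduced graph is encoded by a bounded affine permutation $\pi:\ZZ\to\ZZ$, and it is uniform exactly when $\pi$ is the shift by $k$. By \cite[Lemma~8.2]{MS}, if $\pi(i)>\pi(i+1)$, then adding a bridge of the first kind at $i$ gives a reduced graph with permutation $\pi s_i$. If $\pi^{-1}(i)>\pi^{-1}(i+1)$, then a bridge of the second kind gives a reduced graph with permutation $s_i\pi$.

\begin{lemma}\label{completion}
Let $m$ be an $r$-fold matching of a reduced graph $G$. By adding bridges to $G$, one can obtain a reduced graph $\hG$ with uniform positroid, and an $r$-fold matching $\hatm$ of $\hG$, with the following properties.
\begin{enumerate}
\item The vector $\hatm$ extends $m$ and vanishes on the bridges, and $\langle\hatm,-\rangle=\langle m,-\rangle$. The map $\DD_G$ is obtained from $\DD_{\hG}$ by giving weight $0$ to the bridges and weight $1$ to the other new edges.
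\item Each internal face of $G$ is an internal face of $\hG$, with the same excess.
\item Let $\nu$ be a nonnegative vector indexed by the internal faces of $\hG$. If $\sum_f\nu_f\delta_f$ is nonpositive on every bridge, then $\nu$ is supported on the internal faces of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
A new bridge $e$ splits a boundary face in two. The outer part meets the circle between $i$ and $i+1$. The inner part $f$ may or may not be internal. When it is, the sign $(\delta_f)_e$ depends only on the kind of the bridge, and the two kinds give opposite signs. We use only the kind for which $(\delta_f)_e=1$.

If $\pi$ is not a shift, then both $\pi$ and $\pi^{-1}$ have a descent. We can therefore add a bridge of the chosen kind which keeps the graph reduced and lowers the length of $\pi$. Repeating this, we reach a graph $\hG$ with uniform positroid.

When a leg of multiplicity $a$ is subdivided, regard its inner half as the old edge and give the outer half multiplicity $r-a$. Give each bridge multiplicity $0$. This defines $\hatm$. The same rule with $r=1$ is a boundary-preserving bijection from the matchings of $G$ to the matchings of $\hG$ which avoid the bridges, and (1) follows. All changes take place in boundary faces and on legs, which gives~(2).

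For~(3), set $\nu_f=0$ when $f$ is a boundary face. Let $f$ be an internal face of $\hG$ which is not an internal face of $G$. It became internal when some bridge $e$ was added. The face $f'$ of $\hG$ on the other side of $e$ is either a boundary face or became internal at a later step. The hypothesis at $e$ says that $\nu_f-\nu_{f'}\leq0$. By downward induction on the step, $\nu_{f'}=0$, and so $\nu_f=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec proof}

\subsection{Faces of nonnegative excess}

In view of Proposition~\ref{reduced}, part~(1) of Theorem~\ref{main} is a consequence of the following.

\begin{prop}\label{key}
Let $m$ be an $r$-fold matching of a reduced graph $G$, with $\kappa_f(m)\geq0$ for every internal face $f$. Then exactly one $\theta\in\Theta$ has $\langle m,\theta\rangle\neq0$, and for this one
\[ \theta(\DD_G(z))=z^m. \]
\end{prop}

\begin{proof}
Take $\hG$ and $\hatm$ from Lemma~\ref{completion}, and work in the seed of $\hG$. By Lemma~\ref{konig}, there is some $\theta\in\Theta$ with $\langle m,\theta\rangle\neq0$. Consider any such $\theta$. By Corollary~\ref{permutes}, $\theta\circ\tau^{-1}=\vartheta_g$ for some $g$. Write $x^g=z^\mu$. Equations~\eqref{yhat} and~\eqref{broken} give
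\begin{equation}\label{expansion}
\theta(\DD_{\hG}(z))=\sum_\gamma c(\gamma)\,z^{\mu+\sum_f\nu(\gamma)_f\delta_f}.
\end{equation}
The left side is a polynomial in $z$, because $\theta\in R$. The monomial $z^\mu$ occurs in it, so $\mu\geq0$.

The monomial $z^{\hatm}$ also occurs, so there is a broken line whose vector $\nu$ satisfies
\[ \hatm=\mu+\sum_f\nu_f\delta_f,\qquad\text{or equivalently}\qquad\kappa(\hatm)=g+B\nu. \]
Since $\hatm$ vanishes on the bridges and $\mu\geq0$, the sum $\sum\nu_f\delta_f$ is nonpositive on the bridges. By Lemma~\ref{completion}(3), $\nu$ is supported on the internal faces of $G$. There $\kappa(\hatm)$ is nonnegative, so Lemma~\ref{negative}(1) forces $\nu=0$. Hence $g=\kappa(\hatm)$, and this determines $\theta$.

We now know that $\mu=\hatm$. To compute $\theta\circ\DD_G$, set the weights of the bridges to zero in~\eqref{expansion}. A term survives only if $\sum\nu(\gamma)_f\delta_f$ vanishes on every bridge. In that case $\nu(\gamma)$ is supported on the internal faces of $G$, where $g$ is nonnegative, and Lemma~\ref{negative}(2) forces $\nu(\gamma)=0$. Only the unbent line remains, and it contributes $z^m$.
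\end{proof}

\subsection{Move-equivalence}

\begin{lemma}\label{positroid}
Let $W=(G,m)$ be a web of rank $r$. A set $I$ belongs to the positroid of $G$ if and only if $\langle W,\Delta_IP\rangle\neq0$ for some $P\in R_{r-1}$.
\end{lemma}

\begin{proof}
If $I$ is not in the positroid, then $\Delta_I\circ\DD_G=0$. If $I=\partial M$, then $m-M$ is nonnegative, because $m$ has no zero entries. Write it as a sum of $r-1$ matchings $M_j$, and take $P=\prod_j\Delta_{\partial M_j}$.
\end{proof}

We will use three facts about reduced graphs with a fixed positroid.
\begin{itemize}
\item Their collections $(\Delta_{I(f)})_{f\in F}$ are clusters of a single skew-symmetric cluster structure on the variety $\Pi$, with the boundary faces frozen~\cite{GL}.
\item In a skew-symmetric cluster algebra, suppose a cluster monomial involves a variable outside a given cluster. Then every term of its expansion in that cluster has a negative exponent at some mutable variable~\cite{CKLP}.
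\item Any two of the graphs are connected by moves, through reduced graphs, in such a way that no square move is made at a face whose label the two graphs share~\cite{OS}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Write $W=(G,m)$ and $W'=(G',m')$. Suppose first that $W'$ comes from $W$ by one of the moves (i)--(iii). In \cite[Section~3.4]{MS}, each move comes with a substitution $z\mapsto z'$ for which $\DD_{G'}(z')=\DD_G(z)$. We check that $(z')^{m'}=z^m$.

In (i) and (ii), let $e$ and $e'$ be the edges at the deleted vertex, and let $v$ be an internal neighbor, joined to it by $e$. The substitution multiplies the other edges at $v$ by $z_{e'}$. Their multiplicities sum to $r-m_e=m_{e'}$, so this restores the factor lost with the edge $e'$.

In (iii), let $b_i$ be the weight of the edge of multiplicity $m_i$, and put $\sigma=b_1b_3+b_2b_4$. The edge of the new square with multiplicity $m_i$ gets weight $b_i/\sigma$, and the four connecting edges get weight $1$. Then all the edges at one vertex are multiplied by $\sigma$. The total exponent of $\sigma$ in $(z')^{m'}$ is $r-\sum m_i=0$.

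In each case, Proposition~\ref{key} gives $\theta_{W'}(\DD_G(z))=(z')^{m'}=z^m$. So $\langle W,\theta_{W'}\rangle=1$, and $\theta_{W'}=\theta_W$.

Conversely, suppose that $\theta_W=\theta_{W'}=\theta$. Then $W$ and $W'$ define the same functional. By Proposition~\ref{reduced} and Lemma~\ref{positroid}, $G$ and $G'$ are reduced graphs with the same positroid. Apply Theorem~\ref{twist} to both, now with the twist $\tau$ of that positroid. By Proposition~\ref{key},
\[ \prod_{f}\Delta_{I(f)}^{\kappa_f(m)}=\theta\circ\tau^{-1}=\prod_{f'}\Delta_{I(f')}^{\kappa_{f'}(m')}\qquad\text{on }\Pi, \]
where $f$ and $f'$ run over the faces of $G$ and $G'$. Up to frozen factors, the left side is a cluster monomial. The right side has no negative exponent at a mutable variable. So, for each internal face $f$ of positive excess in $W$, the variable $\Delta_{I(f)}$ belongs to the cluster of $G'$. Comparing weights, $I(f)$ is a face label of $G'$.

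Connect $G$ to $G'$ by moves which leave these labels alone, and carry the multiplicities along. By Lemma~\ref{moves excess}, every square move is made at a face of excess zero. The multiplicities stay positive, since no move creates a leaf. We have thus changed $W$ by flat moves into a web $(G',m'')$. By the first half of the proof, $z^{m''}=\theta(\DD_{G'}(z))=z^{m'}$, and so $m''=m'$.
\end{proof}

\subsection{A face of negative excess}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Let $f$ be an internal face of excess $-d<0$. By Lemma~\ref{completion}, we may replace $W$ by an $r$-fold matching $m$ of a reduced graph $G$ with uniform positroid. The edges of $f$ still have positive multiplicity. Put $\delta=\delta_f$ and $y=z^\delta$. Whenever $z^\mu$ is a Laurent monomial in the cluster $x$, let $\kappa_f(\mu)$ be the exponent of $x_f$ in it. Note that $\kappa_f(\delta)=0$.

The exchange relation at $f$ has the form $x_fx_f'=N(1+y)$, where $N$ is a monomial in the other variables. Hence the Laurent monomials in the mutated cluster are the elements
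\[ u_\mu:=z^\mu(1+y)^{-\kappa_f(\mu)}, \]
and they satisfy $u_\mu u_{\mu'}=u_{\mu+\mu'}$. For $P\in R$, write $P\circ\DD_G=\sum_\mu p_\mu(P)\,u_\mu$. This is the expansion of $P\circ\tau^{-1}$ in the mutated cluster. By Corollary~\ref{permutes} and~\eqref{broken}, $p_\mu(\theta)$ is a nonnegative integer for every $\theta\in\Theta$. Collecting the terms of degree $-d$ in $x_f$, we find
\begin{equation}\label{binomial}
\langle m,P\rangle=\sum_{i=0}^d\binom{d}{i}\,p_{m-i\delta}(P).
\end{equation}
So each $\langle m,\theta\rangle$ is a nonnegative integer.

Call $i\in\{0,\ldots,d\}$ \emph{active} if $p_{m-i\delta}$ is not identically zero on $R_\lambda$. An active index contributes at least $\binom di$ to $\sum_\theta\langle m,\theta\rangle$. It suffices to find an active index $i\geq1$ and an active index $i'\leq d-1$. Indeed, either they are distinct, or they coincide and $\binom di\geq2$.

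Every matching $M$ has $\kappa_f(M)\geq-1$, with equality exactly when it contains every second edge of $f$. Those with equality come in pairs $M$, $M+\delta$ with the same boundary, which we call \emph{lower} and \emph{upper}. Such a pair contributes $z^M(1+y)=u_M$ to a Pl\"ucker coordinate. Any other matching contributes
\[ z^M=\sum_{j=0}^{\kappa_f(M)}\binom{\kappa_f(M)}{j}u_{M+j\delta}. \]
Suppose that $m=M_1+\cdots+M_r$, with $a$ upper and $b$ lower summands. The values of $\kappa_f$ on the other summands add up to $a+b-d$. Multiplying the expansions above, we see that $\prod_j\Delta_{\partial M_j}$ has a positive coefficient at $u_{m-i\delta}$ whenever $d-b\leq i\leq a$. In particular, $\min(a,d)$ and $\max(d-b,0)$ are active. It is therefore enough to find one decomposition with $a\geq1$ and one with $b\geq1$.

Start from any decomposition. Since $\kappa_f(m)<0$, one of its summands belongs to a pair $M$, $M+\delta$. The two members of the pair differ only on the edges of $f$, where $m$ is positive, so both are at most $m$ in every coordinate. Subtracting either one from $m$ and applying Lemma~\ref{konig} gives the two decompositions we need.
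\end{proof}

\appendix

\section{Examples in higher rank}\label{app}

\subsection{A single square}

Let $G$ be a square $v_1v_2v_3v_4$ with four legs, where $v_1$ and $v_3$ are white. Its positroid is the uniform positroid of $Gr(2,4)$. Give the edge $v_iv_{i+1}$ multiplicity $m_i$, so that the excess of the square is $\kappa=r-\sum m_i$. If $\kappa\geq0$, then
\[ \theta_W=\Delta_{23}^{m_1}\Delta_{12}^{m_2}\Delta_{14}^{m_3}\Delta_{34}^{m_4}\Delta_{13}^{\kappa}, \]
and the excess is visible as the exponent of the mutable variable. If $\kappa=-d<0$, the web has pairing $\binom di$ with the cluster monomial
\[ \Delta_{23}^{m_1-i}\Delta_{12}^{m_2-d+i}\Delta_{14}^{m_3-i}\Delta_{34}^{m_4-d+i}\Delta_{24}^{d}, \]
for each $0\leq i\leq d$ which makes the exponents nonnegative. These are the binomial coefficients in~\eqref{binomial}.

\subsection{The benzene ring}\label{app benzene}

Return to the hexagon of Example~\ref{ex hexagon}, now in rank $4$ and with $\lambda=(1,3,1,3,1,3)$. The basis $\Theta_\lambda$ consists of the six monomials listed there, each multiplied by $\Delta_{246}$. Since $\Delta_{246}\circ\DD_G=\alpha+\beta$, their nonzero pullbacks are
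\[ \ell\alpha\beta(\alpha+\beta),\qquad\ell\alpha^2(\alpha+\beta),\qquad\ell\beta^2(\alpha+\beta). \]
The web of weight $\ell\alpha^2\beta$ is the \emph{benzene} web of~\cite{GPPSS}. Its excess is $-1$, and it pairs nontrivially with two theta functions, in agreement with Theorem~\ref{main}(3).

The first of these, $\theta=\Delta_{246}\Delta_{234}\Delta_{456}\Delta_{126}$, is not dual to any non-elliptic web. To see this, note that its dual functional is the coefficient of $\ell\alpha^2\beta$ minus that of $\ell\alpha^3$. If $\theta=\theta_W$, then Lemma~\ref{positroid} shows that the positroid of $W$ is contained in that of the hexagon. By Proposition~\ref{key}, it contains $234$, $456$ and $126$. The relation
\[ \Delta_{124}\Delta_{236}=\Delta_{123}\Delta_{246}+\Delta_{126}\Delta_{234} \]
and its rotations show that it also contains $124$, $346$ and $256$. These six sets form the Grassmann necklace of the hexagon, so the two positroids agree. The hexagon admits no square move, so the graph of $W$ differs from it only by moves at vertices of degree two. The pullback of $\theta$ is then a binomial, contrary to Proposition~\ref{key}. Thus non-elliptic webs already fail to span for $SL_4$.

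\end{document}
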